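# A conformal invariance principle for random planar maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider planar maps built locally from a two-dimensional walk with i.i.d. centred steps of finite variance. We prove that they converge to γ-Liouville quantum gravity under Riemann uniformization and under circle packing. We also prove that random walk on them converges to Brownian motion modulo time change. Every γ∈(0,2) occurs, and nothing is assumed about the moments of degrees or conductances. The examples include the uniform infinite planar triangulation, bipolar-oriented maps and Schnyder woods.

## 1. Introduction

Mating-of-trees bijections encode many random planar maps by random walks. By Donsker's theorem and [DMS], these walks converge to the Brownian motion that encodes Liouville quantum gravity (LQG). A central conjecture is that the conformal geometry of the maps converges too. The best previous results treat particular models.

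- **Mated-CRT maps**, which are defined from LQG itself, converge under the Tutte embedding [GMS2] and under circle packing and uniformization (Holden–Yu [HY1]).
- **Tree-weighted maps** (γ=√2) converge under the same three embeddings [Ho, HY2].
- **Uniform triangulations** converge under the Cardy embedding [HoS] and under circle packing [HWWM].
- **FK maps** (γ>√2) converge under uniformization, together with their metrics [OA1]. Random walk converges, with its time parametrization, for FK–Ising and tree-weighted maps [OA2].

To my knowledge, no combinatorial model with γ<√2 has been treated, and no invariance principle was known for random walk on uniform triangulations. Holden [Ho, §1.3] proposes adapting her strong-coupling method to further bijections. We prove a single theorem for the whole class, under the moment hypothesis of Donsker's theorem.

### 1.1 The models

Let $(\xi_i)_{i\in\mathbb Z}$ be i.i.d. *marks* in a standard Borel space. Each mark determines four nonnegative integers $L_i^\pm,R_i^\pm$ with finite second moments. Assume that the step
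$$X_i=(L_i^+-L_i^-,\ R_i^+-R_i^-)$$
has mean zero and nonsingular covariance. Write its correlation as $-\cos(\pi\gamma^2/4)$ with $\gamma\in(0,2)$. Let $S=(S^L,S^R)$ be the walk with these steps and $S_0=0$.

*Tile* $i$ is a polygon bounded by two arcs. The lower arc consists of $L_i^-$ left sides, one active side and $R_i^-$ right sides. The upper arc consists of $L_i^+$ left sides, one active side and $R_i^+$ right sides. Counting outward from the active side, the upper left sides have *heights* $S_i^L,S_i^L-1,\dots$ and the lower left sides have heights $S^L_{i-1},S^L_{i-1}-1,\dots$.

Glue the upper active side of each tile to the lower active side of the next. Glue each upper left side to the first later lower left side of the same height, and do the same on the right. Both coordinates of $S$ oscillate, so every side is glued and every corner has finite degree. The resulting surface $\mathcal S$ is a plane, since it is built from a line by attaching discs along arcs. A *patch* is a finite set of tiles with their marks, gluings and linear order, up to isomorphism.

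A *map built on the tiling* consists of:

- a locally finite map $M$ with finite faces, whose surface $|M|$ is a plane;
- conductances $c_e\in(0,\infty)$;
- a proper continuous surjection $\pi:\mathcal S\to|M|$.

These are required to be shift-equivariant measurable functions of the marks. The *support* of a cell (vertex, edge or face) is the set of tiles whose image meets its closure.

Let $(\mathbb C,h,0,\infty)$ be a γ-quantum cone. We use the circle-average embedding followed by an independent lognormal dilation. Let $\eta$ be an independent space-filling $\mathrm{SLE}_{16/\gamma^2}$, parametrized by the LQG area $\mu_h$, with $\eta(0)=0$. Its boundary length process $Z=(Z^L,Z^R)$ is a Brownian motion. Choose the positive diagonal matrix $D$ for which $DX_1$ and $Z(1)$ have the same covariance.

*Donsker couplings* at scales $n\to\infty$ are couplings of the marks with $(h,\eta)$, conditionally independent given $Z$, such that $n^{-1/2}DS_{\lfloor n\cdot\rfloor}-Z\to0$ locally uniformly in probability. Tile $i$ is *located* at $\eta(i/n)$. A point $x\in|M|$ is located at the position $p(x)=p_n(x)$ of the first tile in the support of its cell.

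**Definition.** $M$ is *admissible* if the following hold in some sequence of Donsker couplings (equivalently, by Lemma 1, in every one).

- **(A1) Small cells.** For each $T$, uniformly over faces whose support meets $[-Tn,Tn]$, the positions of the support have diameter tending to zero in probability.
- **(A2) Local rule.** There is a measurable rule that reads cells, incidences, supports and conductances from a patch, with the following property. Let $K$ be compact and $V\supset K$ bounded and open. With probability tending to one, the rule gives exactly the part of $M$ located in $K$ from any patch containing the tiles located in $V$.

Call two tiles adjacent if they share a corner. If supports have bounded adjacency diameter and each face can be read from the tiles within bounded distance, then $M$ is admissible, by Lemma 2(a). For example, each tile may carry an arbitrary finite subdivision with arbitrary conductances, specified by its mark.

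### 1.2 The result

**Theorem.** Let $M$ be admissible, and take any Donsker couplings.

**(a) Uniformization.** If $M$ is a triangulation, the surface glued from its equilateral triangles is a.s. parabolic. Let $\varphi:|M|\to\mathbb C$ uniformize it. There are random similarities $\theta_n$ (reflections allowed) such that, for every $R$,
$$\sup\big\{|\theta_n\varphi(x)-p_n(x)|:\ |p_n(x)|\le R\text{ or }|\theta_n\varphi(x)|\le R\big\}\to0\quad\text{in probability}.$$

**(b) Circle packing.** If $M$ is a simple triangulation, it is a.s. circle packing parabolic. The conclusion of (a) holds with $\varphi$ the straight-line embedding given by the packing.

**(c) Random walk.** Run the walk with conductances $c$ from a vertex $x$ located in $B(0,R)$ until its position leaves $B(0,R)$. Compare its quenched law with the law of Brownian motion from $p_n(x)$ stopped on leaving $B(0,R)$, as curves modulo parametrization. The Prokhorov distance tends to zero in probability, uniformly in $x$.

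**(d) Conductance.** There is a deterministic slowly varying sequence $a_n$ such that, for all $z$ and $r<R$, the effective conductance between $\{|p_n-z|\le r\}$ and $\{|p_n-z|\ge R\}$, divided by $a_n$, tends to $2\pi/\log(R/r)$ in probability.

In (a) and (b) it follows that the embedded path through the tiles converges to $\eta$. If the mean number of vertices per tile is finite, the ergodic theorem shows that the normalized vertex counting measure converges to $\mu_h$. Part (c) is the corresponding statement for harmonic embeddings: the discrete harmonic extension of $p_n$ into a disc is within $o(1)$ of $p_n$.

**Corollary.** The theorem applies to the loopless UIPT and its simple core ($\gamma=\sqrt{8/3}$), to infinite bipolar-oriented maps with centred finite-variance steps ($\gamma=\sqrt{4/3}$ when face weights depend only on degree), and to the infinite Schnyder-wood triangulation ($\gamma=1$).

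The theorem concerns whole-plane maps. It makes no claim about graph distances, the clock of the walk, or encodings with dependent steps such as that of FK maps.

### 1.3 Method

Section 3 constructs a Donsker coupling that is local in space. Sections 4–6 then follow the route taken for the uniformization of FK maps in [OA1]: good annuli at many scales, a flow of rectifiable paths, germ triviality and rotation invariance. We use no result of that paper. The covering argument goes back to [HK] and, in LQG, to [GM].

An electrical network is not self-dual, so its conductivity can drift with the scale. Section 7 controls this drift by considering the first scale at which homogenization fails. It also uses the blow-up method of [FM].

**Conventions.** "W.h.p." means with probability tending to one. An $o(1)$ tends to zero in probability, uniformly over objects located in a fixed bounded set. We pass to subsequences and use Skorokhod's theorem to treat countably many convergences as almost sure. Set $Q=2/\gamma+\gamma/2$ and $\chi=2/\gamma-\gamma/2$.

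## 2. Continuum inputs and topology

Put $d_L(s,t)=Z^L_s+Z^L_t-2\min_{[s,t]}Z^L$, and define $d_R$ likewise. We use four standard inputs.

**(I1)** [DMS; see GHS2] The curve $\eta$ is continuous, proper and onto. We have $\eta(s)=\eta(t)$ exactly when $s,t$ are joined by a finite chain of pairs with $d_L=0$ or $d_R=0$. The process $Z$ determines the curve-decorated surface. Thus $(h,\eta)$ is a measurable function of $Z$, followed by an independent rotation and dilation.

**(I2)** [MS, DMS] The unparametrized curve $\eta$ is generated by a whole-plane Gaussian free field (GFF) $g$ modulo $2\pi\chi$, independent of $h$. Write $\Phi=(h,g)$. An orientation-preserving similarity $\theta$ acts by
$$\theta^*\Phi=(h\circ\theta+Q\log|\theta'|,\ g\circ\theta-\chi\arg\theta'),$$
and this preserves the law of $g$.

From a typical point, the ray in the tree coded by $Z^L$ or $Z^R$ is mapped by $\eta$ to a flow line of $g$, and tree length becomes quantum length. Flow lines stopped on leaving an open set $V$, and their lengths, are determined by $\Phi|_V$. For $V'\Subset V$, the unordered collection of excursions of $\eta$ in $V'$ is determined by $g|_V$ [GMS1, Lemma 2.4].

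**(I3)** The law of $h$ is equivalent to that of $h^0-\gamma\log|\cdot|+N$, where $h^0$ is a whole-plane GFF and $N$ is an independent Gaussian. Indeed, give $N$ Lebesgue measure. The resulting measure is dilation invariant, and normalizing the embedding by circle averages factors it into the cone law and Haar measure on dilations.

Consequently $h$ plus a constant has a law equivalent to that of $h$. By the Cameron–Martin theorem, on compact sets avoiding $0$ the law of $h$ is equivalent to that of a GFF normalized away from the set.

**(I4)** The germ σ-field at a point of finitely many independent GFFs is trivial. The circle averages of a whole-plane GFF about a point form a Brownian motion in the logarithm of the radius. The other Fourier modes are independent Ornstein–Uhlenbeck processes with rates $1,2,\dots$. Almost surely, $\limsup_{r\to0}\max_{z\in K}h_r(z)/\log(1/r)\le2$ for compact $K\not\ni0$ [HMP].

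**Lemma 1.** Two sequences of Donsker couplings at scales $n\sim n'$ can be realized with the same marks so that the two positions differ by $o(1)$.

*Proof.* Use the same marks and the same rotation and dilation. Then $Z$ and $Z'$ have the same law and $Z-Z'\to0$. Lusin's theorem, applied to the measurable function in (I1), gives $\eta-\eta'\to0$. ∎

Let $I_1,\dots,I_4$ be the segments $\{\pm3\}\times[-5,5]$ and $[-5,5]\times\{\pm3\}$, and let $I_5=[0,8]\times\{0\}$. An *$I$-crossing at $(z,r)$* is a curve in $|M|$ located within $r/10$ of $z+rI$, with endpoints located within $r/10$ of the two ends of that segment.

**Lemma 2.** The following hold w.h.p.

(a) Tiles sharing a left (right) corner have rescaled times at $d_L$-distance ($d_R$-distance) $o(1)$. Adjacent tiles, and cells whose closures meet, are located within $o(1)$ of each other.

(b) Positions are $o(1)$-dense. A plane curve from $p(x)$ to $p(y)$ is followed within $o(1)$ by the positions of a curve from $x$ to $y$ in $|M|$. This curve can be taken in $M$ between vertices, and in the dual $M^*$ between faces.

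(c) For fixed $r<r'$, every point located outside $B(z,r')$ is joined to infinity by such a curve located outside $B(z,r)$.

(d) The union of any four curves, one $I_j$-crossing at $(z,r)$ for each $j\le4$, meets every curve whose position goes from $B(z,2.1r)$ to the complement of $B(z,6r)$.

*Proof.* The left sides form a tree. Among $O(n)$ tiles, the largest side count is $o(\sqrt n)$. So rescaled tree distances between left corners of tiles $i$ and $j$ equal $d_L(i/n,j/n)+o(1)$. Bounded parts of this tree involve bounded time windows, because $Z^L$ is unbounded below in both time directions. The same holds on the right. Now (a) follows from (I1), compactness and (A1).

For (b), density is clear. Consider two sequences of tiles whose positions have the same limit. Along a subsequence their times converge to $s,t$ with $\eta(s)=\eta(t)$. For each link of the chain in (I1), take the corresponding path in the discrete left or right tree. It has length $o(\sqrt n)$, so all tiles touching it are located near $\eta(s)$. Thus tiles with close positions are joined by curves with small image. Project by $\pi$, use (A1), and concatenate. Pushing a curve into $M$ or $M^*$ moves its positions by $o(1)$.

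For (c), use (b), if necessary, to reach a tile whose time lies beyond all visits of $\eta$ to a large disc. Then follow consecutive tiles to infinity.

For (d), take $z=0$ and $r=1$. Up to symmetry, the given curve has a subcurve crossing $[2.2,4]\times[-4,4]$ horizontally, from $a$ to $b$. Let $c,d$ be the ends of the crossing of $\{3\}\times[-5,5]$. In $\mathbb C$, draw the segments $ac,cb,bd,da$. Join the four points to a fifth by going left, right, up and down respectively to the circle of radius $10$, and then along it. Lift these eight curves by (b).

Together with the two given curves, this is a drawing of $K_5$ in the plane $|M|$. By van Kampen's theorem, two edges with no common endpoint intersect. The only pair not separated by their positions is $ab,cd$. ∎

## 3. A spatially local coupling

Let $\mathbb L$ be the lattice generated by the steps. Choose $q$ with $q\mathbb Z^2\subset\mathbb L$, and let $[\cdot]$ denote coordinatewise rounding to $q\mathbb Z^2$. Given $\Phi$ and parameters $(n,\kappa,\sigma)$, construct marks as follows.

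1. Cut time into *blocks* at the points $u_j$ of a Poisson process of rate $\kappa$.
2. Set $w_j=[\sqrt nD^{-1}Z(u_j)]+N_j$, where the $N_j$ are independent and uniform on $\mathbb L\cap[-\sigma,\sigma]^2$.
3. Fill each block independently with a rate-$n$ Poisson process of i.i.d. marks, conditioned to have total step $w_{j+1}-w_j$. This event has positive probability, by recurrence.

A sequence of parameters is a *scheme* if $\kappa\to\infty$, $\kappa/\sigma\to0$, $\sigma/\sqrt n\to0$, and on each bounded time interval the marked process is within $o(1)$ in total variation of the unconditioned one.

Schemes exist. Fix $\kappa$, let $\sigma=n^{1/4}$, and condition on finitely many cut times. The $N_j$ are asymptotically uniform modulo $q\mathbb Z^2$. So the rescaled mass function of the increments of $(w_j)$ converges to the Gaussian density. By Gnedenko's local limit theorem, the same holds for the continuous-time walk. Scheffé's lemma gives convergence in total variation. Now let $\kappa\to\infty$ slowly. We fix one *standard scheme*, in which $n$ runs through the large integers.

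In any scheme, we replace the marked process by an exactly Poisson one that agrees with it w.h.p. on a slowly growing interval. The rescaled walk is tight, and it is close to $Z$ at the increasingly dense cut times. So we obtain Donsker couplings. In a scheme we locate each tile at $\eta$ of its arrival time, which changes positions by $o(1)$.

**Zooming.** By Brownian scaling, $(e^tn,e^t\kappa,\sigma)$ is again a scheme. Write $\mathbf P^t$ for its law. Running it on $h$ gives the same located tiles as running the original scheme on $h+t/\gamma$. By (I3), any statement about located maps that holds w.h.p. in a scheme therefore holds in all its zooms.

A *pattern* in a compact set $K$ is a sequence $E_n$ of events about the cells located in $K$, with their incidences, conductances and positions. For an orientation-preserving similarity $\theta$, let $E_n^\theta$ be the same event for the positions $\theta^{-1}\circ p$.

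Choose bounded open sets $K\subset V_1\Subset V_2\Subset V_3\Subset V$, with $V$ connected. Finitely many excursions of $\eta$ in $V_3$ meet $V_2$. Let $O(g)$ be the order in which they are traversed. Given $g|_V$, it takes finitely many values.

**Lemma 3 (locality).** Fix a scheme and a pattern. There are functions $k_n$ such that, for every $\theta$ with $0\notin\theta(\overline V)$,
$$\mathbf P(E_n^\theta\mid\Phi)=k_n\big(\theta^*\Phi|_V,\ O(\theta^*g)\big)+o(1).$$
Finitely many such events with disjoint sets $\theta(V)$ are conditionally independent given $\Phi$, up to $o(1)$.

*Proof.* Let $\Phi,\Phi'$ be two configurations, each a fixed similarity image of one with absolutely continuous law. Suppose they agree on $V$ and have the same $O$. We couple the two constructions so that w.h.p. the located maps agree in $K$.

The cut points $\eta(u_j)$ form a Poisson process of intensity $\kappa\mu_h$. Use the same cut points in $V$. Then w.h.p. the blocks starting in $V_2$ have the same traces, durations and order in both constructions.

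For a cut point $x\in V$, let $\Delta(x)$ be the difference between the values of $Z$ and $Z'$ when $x$ is visited. Suppose $x\in V_3$, and $y$ is a cut point close enough to $x$ in either of the two left trees. The required closeness does not depend on $n$. Then the left flow lines from $x$ and $y$ merge before leaving $V$. The difference of their lengths up to merging is the height difference of $x$ and $y$. By (I2),
$$\Delta^L(x)=\Delta^L(y).\tag{1}$$
The same holds on the right.

A bounded lattice shift changes the law of $N_j$ by $O(1/\sigma)$, and there are $O(\kappa)$ cut points in $V$. So we can couple the noises so that w.h.p.
$$w(x)-w'(x)=[\sqrt nD^{-1}\Delta(x)]\quad\text{at every cut point }x\in V.$$
By (1), the blocks starting in $V_2$ have the same total steps. Fill them with the same marks.

Consider an upper left side of a tile located in $V_1$, in the block starting at $x$. Let its partner lie in the block starting at $y$ in the first construction, and at $y'$ in the second. By Lemma 2(a), $y,y'\in V_2$ and (1) applies to both. So these three blocks have the same order and the same relative left heights in both constructions. In each construction, the partner is the first later lower left side of the same height within these three blocks. Hence the partners agree. The other left and right sides are treated identically, and active sides join consecutive tiles. The patches located in $V_1$ therefore agree, and (A2) completes the coupling.

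Fix one allowed $\theta_1$, and let $k_n$ be the conditional probability of $E_n^{\theta_1}$ given the data $(\theta_1^*\Phi|_V,O(\theta_1^*g))$. By (I2) and (I3), the data for different $\theta$ have equivalent laws. Given $\Phi$, draw $\Phi_1$ conditioned to have $\theta_1$-data equal to the $\theta$-data of $\Phi$. The coupling shows that $\mathbf P(E_n^\theta\mid\Phi)-\mathbf P(E_n^{\theta_1}\mid\Phi_1)\to0$. Averaging over $\Phi_1$ gives the formula.

Finally, keep $\Phi$ fixed and resample the cut points outside $\theta(V)$, together with their noises and filling variables. The same argument shows that w.h.p. the event is unchanged. It is thus asymptotically a function of $\Phi$ and of the variables attached to $\theta(V)$. These variables are conditionally independent for disjoint sets. ∎

In particular, if $E_n^\theta$ holds w.h.p. for one allowed $\theta$, it does so for all of them.

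For rational $r>0$, let $E_{n,r}$ be a pattern in a disc of radius $O(r)$ about $0$. Write $E_{n,r}(z,\alpha)$ for its transport by $w\mapsto z+e^{i\alpha}w$.

**Lemma 4 (zero–one law).**

(a) For distinct nonzero $z,z'$ and any $\alpha,\alpha'$, consider $E_{n,r}(z,\alpha)$ and $E_{n,r}(z',\alpha')$. Their covariance and the difference of their probabilities tend to zero as $n\to\infty$ and then $r\to0$.

(b) Suppose the located maps, along a subsequence, are realized on a space carrying a random measurable set $G$ with $\mathbf P(|G|>0)>0$. Suppose that, for a fixed $\alpha$ and almost every $z\in G$,
$$\lim_{r\to0}\liminf_n\mathbf 1_{E_{n,r}(z,\alpha)}=1.$$
Then along this subsequence $\lim_{r\to0}\liminf_n\mathbf P(E_{n,r}(z,\alpha'))=1$ for all $z\ne0$ and all $\alpha'$.

*Proof.* (a) Apply Lemma 3 with $V$ a disc of radius $O(r)$. By scale invariance, with probability tending to one as $r\to0$, all visits to $V$ lie in a single excursion in $B(0,\sqrt r)$. On this event $O$ can be read from the field in $B(0,2\sqrt r)$.

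Near $0$, the two pulled-back pairs of fields have a joint law that is absolutely continuous with respect to that of four independent zero-boundary GFFs, two of them taken modulo $2\pi\chi$. By germ triviality and reverse martingale convergence, the density on $B(0,2\sqrt r)$ tends to $1$ in $L^1$. So the two arguments of $k_n$ are asymptotically independent and identically distributed in total variation.

(b) Assume $G$ is bounded. If the conclusion fails, there are $r_j\to0$ and arbitrarily large $n_j$ along which the probability tends to some $b<1$. Let $Y_j(z)$ be the indicator of $E_{n_j,r_j}(z,\alpha)$.

By (a) and Fatou's lemma, we can take $n_j$ so large that the mean and covariance of $Y_j$ tend to $b$ and $0$ in $L^1_{\rm loc}$, while $\mathbf E\int_G(1-Y_j)\to0$. Then $\int_A(Y_j-b)\to0$ in probability for every square $A$. By approximation, this also holds for $A=G$. Hence $b|G|=|G|$, a contradiction. ∎

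## 4. Upper bounds for moduli

We treat four notions of length together.

| Case | Paths $\omega$ | Length $\rho(\omega)$ | Energy $\lVert\rho\rVert^2$ |
|---|---|---|---|
| E | in $M$ | $\sum_e\rho(e)$ | $\sum c_e\rho(e)^2$ |
| E* | in $M^*$ | $\sum_e\rho(e)$ | $\sum c_e^{-1}\rho(e)^2$ |
| V | in $M$ | $\sum_{uv}(\rho(u)+\rho(v))$ | $\sum\rho(v)^2$ |
| C | in the equilateral surface | $\int_\omega\rho\,ds$ | $\int\rho^2$ |

The *modulus* of a path family is the infimal energy of a metric $\rho\ge0$ giving every path length at least $1$. Let $\operatorname{cap}_n(z;r,R)$ be the modulus of the paths from $\{|p-z|\le r\}$ to $\{|p-z|\ge R\}$. In case E this is the effective conductance. Let $\operatorname{mod}_n(z,r,I)$ be the modulus of the $I$-crossings at $(z,r)$. A star denotes the dual case, where E and E* are dual to each other and V and C are self-dual.

A family of modulus $m\in(0,\infty)$ carries a probability measure $\mathsf P$, with an associated metric $\zeta$, such that
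$$\mathsf E\,\rho(\omega)\le\langle\rho,\zeta\rangle\ \text{ for all }\rho,\qquad\|\zeta\|^2\le2/m.\tag{2}$$
For graphs this is the minimax theorem. For case C see [ADS].

**Lemma 5.** W.h.p., if $\operatorname{mod}_n(z,r,I_j)\ge m$ for all $j\le4$, then $\operatorname{cap}^*_n(z;2r,7r)\le32/m$.

*Proof.* Let $\zeta$ be the sum of the four metrics from (2), so that $\|\zeta\|^2\le32/m$. By Lemma 2(d), every crossing of the annulus meets one of the four random paths. In case V it therefore has $\zeta$-length at least $1$. In case E every dual crossing has length at least $1$ for the metric $c_e\zeta(e)$, whose dual energy is $\|\zeta\|^2$. Case E* is symmetric.

In case C, enlarge the two plates to unions of closed faces. Let $u$ be the equilibrium potential, with energy $\mathcal E$. Every compact set separating the plates satisfies $\int|\nabla u|\,ds\ge\mathcal E$, because the total flux is $\mathcal E$. Taking $\rho=|\nabla u|$ in (2) gives $\mathcal E\le\|\zeta\|\sqrt{\mathcal E}$. ∎

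Let $\Lambda_n>0$ be deterministic. A scheme has **property U(Λ)** if there is a constant $C$ such that, for every $R$, there are metrics $\rho_n$ satisfying:

- $|p(x)-p(y)|\le\rho_n(\omega)+o(1)$ for all paths $\omega$ from $x$ to $y$ located in $B(0,R)$;
- the energy of $\rho_n$ located in any compact set $K$ is at most $(C|K|+o(1))\Lambda_n$.

Under U(Λ), set $\operatorname{Re}P_n(x)=\inf_y(\operatorname{Re}p(y)+\operatorname{dist}_{\rho_n}(x,y))$, using paths located in $B(0,R)$. Define $\operatorname{Im}P_n$ likewise. Then $P_n=p+o(1)$, and both coordinates of $P_n$ are 1-Lipschitz for $\rho_n$. Testing with $\rho_n/|p-z|$ gives, for a constant $C'$ and w.h.p.,
$$\operatorname{cap}_n(z;r,R)\le C'\Lambda_n/\log(R/r).\tag{3}$$

### 4.1 The reference annulus

Take $K_0=\{1.5\le|w|\le7.5\}$, $V_0=\{1<|w|<8\}$ and $\theta_{z,r}(w)=z+rw$. Let $\mathsf m$ be the law of $\theta_{20,1}^*\Phi|_{V_0}$. Let $\mathsf m_c$ be the law of $(h^0,g^0+c)|_{V_0}$, where $h^0,g^0$ are independent GFFs with zero average on $\{|w|=10\}$. By the Cameron–Martin theorem these laws are equivalent, and the densities $d\mathsf m_c/d\mathsf m$, for $0\le c\le2\pi\chi$, are uniformly integrable.

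For a pattern in $K_0$, let $\bar k_n$ be the average of $k_n$ over $O$, given $g|_{V_0}$. Let $\varpi(g|_{V_0})>0$ be the smallest nonzero conditional probability of a value of $O$. By Lemma 3 and zooming,
$$k_n\le\bar k_n/\varpi,\qquad \mathbf P^t\big(E_n^{\theta_{20,1}}\big)=\int\bar k_n(\phi+t/\gamma)\,\mathsf m(d\phi)+o(1).\tag{4}$$
Here and below, constants are added to the first field.

Put $\varepsilon=20^{-5}$. Choose $\varepsilon_0\in(0,1/2)$ so that, for every function $0\le k\le1$,
$$\int k\,d\mathsf m\le2\varepsilon_0\quad\Longrightarrow\quad\sup_c\int\min(1,k/\varpi)\,d\mathsf m_c\le\varepsilon^4/2.\tag{5}$$
In the standard scheme, define
$$\lambda(n)=\inf\{x:\mathbf P(\operatorname{cap}_n(20;4,5)>x)\le\varepsilon_0\},$$
and set $\lambda(x)=\lambda(\lfloor x\rfloor)$ for real $x$. This is finite and positive for large $n$. By Lemma 1, in every scheme
$$\mathbf P(\operatorname{cap}_n(20;3,6)>\lambda(n))\le\varepsilon_0+o(1).\tag{6}$$

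Given a compact set $K\not\ni0$, let $\widetilde{\mathbf P}$ be the equivalent law obtained by reweighting $h$ so that, near $K$, it is a GFF normalized on a large surrounding circle. Put
$$\beta(z,r)=\gamma\big(h_{10r}(z)+Q\log r\big).$$
Under $\widetilde{\mathbf P}$, this is a Brownian motion in $\log(1/r)$ with negative drift. Given the circle averages of $\Phi$ about $z$ at radii at least $10r$, the field $\theta_{z,r}^*\Phi|_{V_0}$ has the law of $\phi+\beta(z,r)/\gamma$. Here $\phi\sim\mathsf m_c$ and $c=g_{10r}(z)$.

### 4.2 From smaller scales to larger ones

**Proposition 6.** There are $\delta_0,C_0>0$, depending only on $\gamma$, with the following property. Fix a scheme, $s\le0$ and $\delta\in\{0,\delta_0\}$. Suppose that, for each $t\le s$,
$$\lambda(e^tn)\le\Lambda_ne^{\delta(s-t)}\quad\text{for all large }n\text{ in the scheme}.$$

(i) If $\delta=0$, then U(Λ) holds.

(ii) If $\delta=\delta_0$ and the scheme is a subsequence of the standard one, then $\lambda(n)\le C_0\Lambda_n$ for large $n$.

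*Proof.* **Step 1: covers give metrics.** Let $r_i=20^{-i}$, and call the grid squares of side $r_i$ *generation $i$*. For a square $A$ with centre $z_A$ and side $r_A$, put $\operatorname{cap}(A)=\operatorname{cap}_n(z_A;2r_A,7r_A)$. Choose a metric $\rho_A$ for this annulus with energy at most $2\operatorname{cap}(A)$, supported within $8r_A$ of $z_A$.

Suppose $K$ is covered by non-overlapping squares from a fixed finite range of generations $i\ge i_0$. Put $\rho=9\max_Ar_A\rho_A$. A path starting in $A$ has length at least $9r_A$ by the time it reaches distance $7r_A$ from $z_A$. At that time it has moved less than $9r_A$. Restarting there, we get for paths located in $K$
$$|p(x)-p(y)|\le\rho(\omega)+9r_{i_0},\qquad\|\rho\|^2\le162\sum_A|A|\operatorname{cap}(A).\tag{7}$$
The energy located in a given set involves only the squares within $8r_{i_0}$ of it.

**Step 2: bad scales.** Fix a compact $K\not\ni0$ and work under $\widetilde{\mathbf P}$, with $i_0$ large enough that all circles below lie in the reweighted region. Write $\beta_i=\beta(z,r_i)$. Let $B_i(z)$ be the event that $\beta_i\le s$ and at least one of the following holds:
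$$\operatorname{cap}_n(z;3r_i,6r_i)>\Lambda_ne^{\delta\lceil s-\beta_i\rceil},\qquad\max_{|w-z|\le2r_i}|\beta(w,0.4r_i)-\beta_i|>C_1.$$
Choose $C_1$ so that the second event has probability at most $\varepsilon^4/2$.

Let $\mathcal R_j$ be generated by the circle averages about $z$ at radii at least $10r_j$. We claim that, for $H\in\mathcal R_j$ and any finite set $I$ of integers $i\ge j$,
$$\limsup_n\widetilde{\mathbf P}\Big(H\cap\bigcap_{i\in I}B_i(z)\Big)\le\varepsilon^{|I|}\,\widetilde{\mathbf P}(H).\tag{8}$$

Apply Lemma 3 for each value of $\lceil s-\beta_i\rceil$, and use $k_n\le\bar k_n/\varpi$. This gives
$$\widetilde{\mathbf P}\Big(\bigcap_{i\in I}B_i\ \Big|\ \Phi\Big)\le\prod_{i\in I}F_i+o(1).$$
Here $F_i=0$ if $\beta_i>s$. Otherwise $F_i$ is the maximum of $\min(1,\bar k_n/\varpi)$ and the indicator of the second event. It depends only on $\beta_i$ and on $\Phi$ in $\theta_{z,r_i}(V_0)$. Apply (6) to the scheme zoomed by $t=\beta_i$. Together with the hypothesis, (4) and (5), this gives $\limsup_n\widetilde{\mathbf E}[F_i\mid\mathcal R_i]\le\varepsilon^4$.

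Now condition on all the circle averages, $\mathcal R_\infty$. The annuli are separated by gaps of radius ratio at least $2.5>\sqrt3$. By Nelson's hypercontractivity theorem, the Ornstein–Uhlenbeck semigroup across a gap is a contraction from $L^2$ to $L^4$. By Hölder's inequality, multiplication by $F_i$ maps $L^4$ to $L^2$ with norm $\|F_i\|_4$. Iterating gives the checkerboard estimate of [GRS]:
$$\widetilde{\mathbf E}\Big[\prod F_i\ \Big|\ \mathcal R_\infty\Big]\le\prod\widetilde{\mathbf E}[F_i\mid\mathcal R_\infty]^{1/4}.$$
The $i$-th factor is $\mathcal R_{i+1}$-measurable. By Jensen's inequality, its mean given $\mathcal R_i$ is at most $\varepsilon+o(1)$. Integrating from the innermost scale outward proves (8).

**Step 3: a cover.** For a square $A$, put $\bar\beta(A)=\max_{w\in A}\beta(w,0.4r_A)$. Call $A$ *good* if
$$\bar\beta(A)\le s\quad\text{and}\quad\operatorname{cap}(A)\le\Lambda_ne^{\delta(s-\bar\beta(A)+C_1+1)}.$$
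Let $z\in A$, with $A$ of generation $i$. If $\beta(z,r_i)\le s-C_1$ and $B_i(z)$ fails, then $A$ is good, because $\operatorname{cap}(A)\le\operatorname{cap}_n(z;3r_i,6r_i)$.

Since $Q>2$, (I4) shows that, with probability tending to one as $J\to\infty$, we have $\beta(z,r_i)\le s-C_1$ for all $i\ge J$ and all $z$ near $K$. There are $O(20^{4J})$ squares of generation $2J$ meeting $K$. Apply (8) at their centres, with $I=[J,2J]$, and take a union bound. As $n\to\infty$ and then $J\to\infty$, with probability tending to one, $K$ is covered by good squares of generations in $[i_0,2J]$. *Select* the maximal ones that meet $K$.

If $\delta=0$, every selected square has $\operatorname{cap}(A)\le\Lambda_n$. Take $K=\{1/R'\le|z|\le R\}$ in (7). Cutting a path at its first and last visits to $B(0,1/R')$ adds an error $O(1/R'+r_{i_0})$. Letting $i_0$ and $R'$ tend to infinity slowly proves (i).

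**Step 4: the cost of the cover.** For (ii), take $K=\overline B(20,6)$ and $i_0=1$. Set $W(z)=e^{\delta(s-\bar\beta(A))}$ if $z$ lies in a selected square $A$, and $W(z)=0$ otherwise. When the cover exists, (7) gives
$$\operatorname{cap}_n(20;4,5)\le C\Lambda_n\int W.$$

Fix $z$, and let $k$ be the generation of its selected square. Let $\tau$ be the first real $u\ge1$ with $\beta(z,20^{-u})\le s$, and put $j=\lceil\tau\rceil$. If $k\le j+m$, then $W(z)\le e^{\delta Y_m}$, where
$$Y_m=\max_{\tau\le u\le\tau+m+2}\big(s-\beta(z,20^{-u})\big).$$
By the strong Markov property, $\widetilde{\mathbf E}e^{2\delta Y_m}\le Ce^{C\delta m}$, uniformly in $z$, $s\le0$ and $\delta\le1$.

If $k>j+2m$, then either $\beta_i>s-C_1$ for some $i\ge j+m$, or $B_i(z)$ holds for all $i\in[j+m,j+2m]$. The negative drift bounds the first event, and (8) on each value of $j$ bounds the second. So $\limsup_n\widetilde{\mathbf P}(k>j+2m)\le Ce^{-cm}$.

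By Cauchy–Schwarz, $\limsup_n\widetilde{\mathbf E}\int W\le C$ if $\delta_0$ is small, uniformly in $J$ and $s$. Markov's inequality and $\mathbf P\ll\widetilde{\mathbf P}$ give (ii). ∎

## 5. Crossing thin tubes

The next statement plays the role of a Russo–Seymour–Welsh estimate. It needs no correlation inequality.

**Proposition 7.** Suppose a scheme satisfies U(Λ) and $\mathbf P(\operatorname{cap}_n(20;4,5)\ge\Lambda_n/2)\ge\varepsilon_0$. Then, along a subsequence, there is $c>0$ such that for all $j\le5$ and $z\ne0$,
$$\lim_{r\to0}\liminf_n\mathbf P\big(\operatorname{mod}_n(z,r,I_j)\ge c\Lambda_n\big)=1.$$

*Proof.* On the given event, take $\mathsf P_n,\zeta_n$ from (2), using crossings located in $B(20,6)$. Let $\nu_n$ be $\Lambda_n$ times the energy measure of $\zeta_n$, pushed forward by $p$. Its mass is at most $4$.

By U(Λ) and Cauchy–Schwarz, the curves $P_n\circ\omega$, interpolated linearly in the graph cases, have bounded expected length. Their laws are therefore tight in constant-speed parametrization. Pass to a joint limit of these laws and of $\nu_n$. With positive probability, we obtain a law $\mathsf P$ on nonconstant rectifiable curves and a finite measure $\nu$.

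Cauchy–Schwarz and lower semicontinuity give $\mathsf E\,\mathrm{length}(\omega\cap A)\le C|A|^{1/2}$ for open sets $A$ with null boundary. By monotone convergence, this holds for all open sets. So the expected arclength measure is absolutely continuous.

Parametrize $\omega$ by arclength. Given a unit vector $v$ and $r_0>0$, call a time $t$ *straight* if $\omega$ is defined on $[t-r_0,t+r_0]$ and, on this interval,
$$|\omega(t')-\omega(t)-(t'-t)v|\le10^{-3}|t'-t|.$$
Almost every time is straight for some $(v,r_0)$ in a fixed countable set. So we can choose deterministic $(v,r_0)$ for which the expected arclength measure $\ell$ of straight times is nonzero with positive probability.

Rotate $I_j$ about $0$ to a segment $I$ parallel to $v$. Let $B$ be the disc of radius $r/100$ about the midpoint of $z+rI$, where $5r<r_0$. Each straight time spent in $B$ is the centre of a subcurve that follows $z+rI$ from end to end within $r/50$. So the straight times in $B$ have measure at most $20rN$, where $N$ is the maximal number of non-overlapping such subcurves.

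For large $n$, approximating paths contain at least as many non-overlapping $I$-crossings at $(z,r)$. Apply (2) to a nearly extremal metric for these crossings. This gives
$$\ell(B)\le20r\,\nu\big(\overline B(z,10r)\big)^{1/2}\ \liminf_n\big(\operatorname{mod}_n(z,r,I)/\Lambda_n\big)^{1/2}.$$

At almost every point $z$ where $\ell$ has positive density, Lebesgue differentiation shows that $\ell(B)/r^2$ has a positive limit and that $\nu(\overline B(z,10r))=O(r^2)$. So for some deterministic $c>0$, the hypothesis of Lemma 4(b) holds for the event $\operatorname{mod}_n(z,r,I)\ge c\Lambda_n$. That lemma gives the conclusion for every rotation of $I$, including $I_j$. ∎

If $\lambda$ is unbounded, its *record scales* are the integers $n$ with $\lambda(n)=\max_{n_0\le m\le n}\lambda(m)$, for a fixed large $n_0$. Along them, Propositions 6(i) and 7 both apply with $\Lambda_n=\lambda(n)\to\infty$.

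## 6. Uniformization and circle packing

Use case C for part (a) and case V for part (b). By Lemma 1, it suffices to treat the standard scheme.

**Step 1: $\lambda$ is bounded.** Suppose not, and work along record scales. By Proposition 7 and Lemma 5, for small fixed $r$ and large $n$, with positive probability
$$c\Lambda_n\le\operatorname{mod}_n(z,r,I_5)\le\operatorname{cap}_n(z;2r,7r)\le32/(c\Lambda_n).$$
This is impossible as $\Lambda_n\to\infty$. Hence Proposition 6(i) gives U(1) along the whole sequence, and (3) holds with $\Lambda_n=1$.

**Step 2: parabolicity.** Fix a face whose support contains tile $0$. The modulus of the paths from this face to infinity has a law that does not depend on $n$. By (3) it is w.h.p. at most $C'/\log R$, for every $R$. So it vanishes a.s. In case C this is parabolicity. In case V it is equivalent to circle packing parabolicity [HeS1].

**Step 3: a three-point inequality.** Let $E$ be a path containing $x$ and $x'$, and put $d=|\varphi(x)-\varphi(x')|$. Let $F$ be a path from $y$ to infinity, with $|\varphi(y)-\varphi(x)|<10d$. In case V these points are vertices. We claim that the paths joining $E$ to $F$ have modulus at least an absolute constant $c_1>0$.

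Centre coordinates at $\varphi(x)$. Take a circle with radius uniform in $(d/2,d)$ and a circle with radius uniform in $(11d,12d)$. Take a horizontal chord of the larger circle at height uniform in $(0,d/2)$. The union of the three curves is connected and meets both $\varphi(E)$ and $\varphi(F)$. In case C, its expected $\rho$-length is at most $C\|\rho\|$, by Cauchy–Schwarz and conformal invariance.

In case V, the discs that this union meets form a connected subgraph joining $E$ to $F$, because every interstice is triangular. Let $d_v$ be the diameter of the part of the disc of $v$ inside $B(0,12d)$. That disc is met with probability at most $Cd_v/d$. Comparing areas gives $\sum d_v^2\le Cd^2$. Cauchy–Schwarz again bounds the expected length by $C\|\rho\|$. This proves the claim.

Combine the claim with (3) and Lemma 2(b,c). There is a constant $H$ such that, for each $z$ and $l$, w.h.p.
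$$|\varphi(x)-\varphi(x')|\le\tfrac1{10}|\varphi(y)-\varphi(x)|\tag{9}$$
for all $x,x'$ located in $B(z,l)$ and all $y$ located outside $B(z,Hl)$.

**Step 4: a quasiconformal limit.** Normalize $\varphi$ by a similarity to $\varphi_n$, so that two vertices located within $o(1)$ of $0$ and $1$ are sent to $0$ and $1$.

Apply (9) with $l=1/(3H)$ and with $y$ one of these two vertices, along a chain of discs. This shows that $\varphi_n$ is locally bounded. By (9), the oscillation of $\varphi_n$ over $B(z,l)$ is at most one tenth of its oscillation over $B(z,2Hl)$. This gives asymptotic equicontinuity.

So along a subsequence $\varphi_n=\psi\circ p+o(1)$, for a random continuous $\psi$ fixing $0$ and $1$. Moreover,
$$|\psi(w)-\psi(z)|\le\tfrac1{10}|\psi(w')-\psi(z)|\quad\text{whenever }|w'-z|>H|w-z|.$$
A fibre of $\psi$ containing two points would be both open and closed. Hence $\psi$ is injective. Its inverse has linear dilatation at most $H$. So $\psi$ is a quasiconformal homeomorphism of $\mathbb C$, possibly reversing orientation. By (9), points with bounded image under $\varphi_n$ have bounded position.

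**Step 5: $\psi$ is a similarity.** We use the He–Schramm theorem [HeS2], in the form proved in [HY1]. Suppose a sequence of disc triangulations has two circle packings whose meshes tend to zero and whose boundary discs approach the boundaries of two Jordan domains. Suppose the induced maps keep the image of one interior point away from the boundary. Then these maps converge locally uniformly, along a subsequence, to a conformal map (or an anticonformal one, if the orientations differ).

The derivative $D\psi$ exists and is invertible almost everywhere. Let $A$ be an invertible matrix in its essential range with respect to probability times area.

Fix $\epsilon>0$. Let $E_{n,r}$ be the event that the faces located in $B(0,r)$ have an embedding $\varphi'$ with $|\varphi'-A(p/r)|\le\epsilon$. In case V the embedding must come from a circle packing. In case C it must be conformal or anticonformal.

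At points where $\|D\psi(z)-A\|<\epsilon/2$, the map $(\varphi_n-\psi(z))/r$ shows that $E_{n,r}(z,0)$ holds for small $r$ and large $n$. By Lemma 4(b), for suitable $r$ and $n$, both $E_{n,r}(1,0)$ and $E_{n,r}(1,-\pi/2)$ hold with probability close to one.

Let $\epsilon\to0$. We obtain deterministic finite pieces of triangulation, each with two embeddings of vanishing mesh. The transition maps converge on $A(\mathbb D)$ to $w\mapsto A(iA^{-1}w)$. Restrict to the faces meeting a smaller ellipse, and fill in holes, to get disc triangulations. By the He–Schramm theorem in case V and Weierstrass's theorem in case C, this linear map is a similarity. Its eigenvalues are $\pm i$, so it is multiplication by $\pm i$. Thus $A$ is complex linear or antilinear.

It follows that $\psi$ is 1-quasiconformal, so $\psi(z)=z$ or $\psi(z)=\bar z$. Every subsequence has a further subsequence of this kind. This proves (a) and (b). ∎

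## 7. Random walk

We now use cases E and E*, with quantiles $\lambda$ and $\lambda^*$. Call a scheme *two-sided* if, for some $\Lambda_n$, it has U(Λ) in case E and U(1/Λ) in case E*. We first show that two-sided schemes homogenize. We then show that the standard scheme is two-sided.

### 7.1 Two-sided schemes

Let $\mathcal E_n(u;K)=\Lambda_n^{-1}\sum c_e|\nabla u(e)|^2$, where the sum is over edges located in $K$.

**Circuits.** Fix $r<R$. W.h.p., for every function $u$ there is a cycle in $M$ with the following properties. It surrounds everything located in $B(z,r/2)$, it and its interior are located in $B(z,2R)$, and on it
$$(\operatorname{osc}u)^2\le\Lambda_n\operatorname{cap}_n^*(z;r,R)\ \mathcal E_n(u;B(z,2R)).\tag{10}$$

To see this, let $v$ be the dual equilibrium potential, equal to $1$ inside. For $0<t<1$, Lemma 2(b) places all faces located in $B(z,2r/3)$ in one finite component of $\{v>t\}$. Its outer boundary is a cycle, and Lemma 2(c) locates the interior of this cycle. The variation of $u$ along the cycle, integrated over $t$, is at most $\sum_e|\nabla u(e)||\nabla v(e^*)|$. Cauchy–Schwarz gives (10).

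**Lemma 8.** Let $\Omega$ be bounded and open. Let $F$ be a finite union of closed discs and complements of open discs, and let $f$ be continuous. Let $u_n$ be random functions on the vertices located in $\Omega$, with bounded values and energies. Suppose they are harmonic off $F$ in the induced network, and equal to $f\circ p+o(1)$ on $F$.

Then along a subsequence $u_n=u\circ p+o(1)$ locally uniformly in $\Omega$, and the energy measures converge to a measure $\nu$. The limit $u$ is continuous and equals $f$ on $F$. Off $F$, it is locally in $W^{1,2}$ and almost everywhere differentiable.

*Proof.* By (3) for the dual, the right side of (10) is $O(1/\log(R/r))$. At a point $z\notin F$, the maximum principle gives asymptotic equicontinuity.

At a point $z\in F$, take $r\ll R\ll1$. A curve in the interior of $F$ runs from $B(z,r/2)$ to outside $B(z,2R)$. By Lemma 2(b), the cycle therefore has a vertex located in $F$. The maximum principle shows that $u_n$ is close to $f(z)$ inside the cycle.

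This gives the limit. For small discs off $F$, (10) yields
$$\big(\operatorname{osc}_{B(z,r)}u\big)^2\le C\,\nu\big(\overline B(z,8r)\big).\tag{11}$$
Integrating in $z$ bounds the difference quotients of $u$ in $L^2$. At almost every $z$ the right side is $O(r^2)$, so Stepanov's theorem gives differentiability. ∎

**Proposition 9.** Every two-sided scheme has a subsequence and deterministic constants $a,a^*>0$ with the following properties.

(i) Every limit in Lemma 8 is harmonic off $F$, and $\nu=a|\nabla u|^2\,dz$ there.

(ii) In probability,
$$\frac{\operatorname{cap}_n(z;r,R)}{\Lambda_n}\to\frac{2\pi a}{\log(R/r)},\qquad\Lambda_n\operatorname{cap}^*_n(z;r,R)\to\frac{2\pi a^*}{\log(R/r)}.$$

(iii) We have $C_2^{-1}\le aa^*\le C_2$, where $C_2$ is an absolute constant.

*Proof.* Let $E^{\epsilon,b}_{n,r}$ be the event that some function $v$ on the vertices located in $B(0,r)$ satisfies $|v-\operatorname{Re}p|\le\epsilon r$ and has normalized energy at most $b\pi r^2$ in the induced network. Pass to a subsequence along which $\mathbf P(E^{\epsilon,b}_{n,r}(1,0))$ converges for all positive rational $\epsilon,b,r$.

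Let $a$ be the infimum of those $b$ for which, for every $\epsilon$, these limits tend to $1$ as $r\to0$. Testing with $P_n$ shows that $a<\infty$. By Lemma 4(a), changing the nonzero base point or the direction gives the same $a$.

*Lower bound.* We claim that $d\nu/dz\ge a|\nabla u|^2$ almost everywhere off $F$. If not, there is a rational $b<a$ such that $d\nu/dz<b|\nabla u|^2$ on a set of positive area with positive probability. For each $\epsilon$ there is then a deterministic vector $\xi\ne0$ such that the set
$$G=\{|\nabla u-\xi|<\epsilon|\xi|/2,\ \ d\nu/dz<b|\xi|^2\}$$
has positive area with positive probability. For almost every $z\in G$, the function $(u_n-u(z))/|\xi|$ shows that $E^{\epsilon,b}_{n,r}(z,\arg\xi)$ holds for small $r$ and large $n$. Lemma 4(b) gives $a\le b$, a contradiction.

*Approximation.* We claim that every continuous, compactly supported $f\in W^{1,2}$ has approximations $f_n=f\circ p+o(1)$ with
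$$\limsup_n\mathcal E_n(f_n;K)\le a\int_K|\nabla f|^2\quad\text{for every compact }K.\tag{12}$$

First let $f$ be smooth, and fix a small $\delta>0$. By Vitali's theorem, we can cover all but area $\delta$ of a bounded region by finitely many disjoint, arbitrarily small discs $B_j=B(z_j,r_j)$ with the following property. With probability at least $1-\delta$ for large $n$, there is a function $v_j$ on $B_j$ with
$$|v_j-f(P_n)|\le\delta^2r_j,\qquad\text{energy at most }(a+\delta)|\nabla f(z_j)|^2|B_j|.$$

Take cutoffs $\vartheta_j$ supported in $B_j$, equal to $1$ on $B(z_j,(1-\delta)r_j)$, with gradient at most $2/(\delta r_j)$. Where $v_j$ exists, replace $f(P_n)$ by
$$\vartheta_j(P_n)v_j+(1-\vartheta_j(P_n))f(P_n).$$
The gradient of the cutoff contributes $O(\delta)\rho_n$. The transition layers, the failed discs and the uncovered set have expected total area $O(\delta)$. By U(Λ), the function $f(P_n)$ has energy at most a constant times that area there. Letting $\delta\to0$ slowly proves (12) in probability.

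Along a further subsequence, (12) holds a.s. for a countable dense family of smooth functions. Diagonal approximation extends it to all $f$ simultaneously.

*Minimality.* Let $0\le\vartheta\le1$ be smooth and compactly supported in $\Omega\setminus F$. Let $w$ be smooth and supported in the interior of $\{\vartheta=1\}$. Take $f=u+w$ near the support of $\vartheta$, and compare $u_n$ with
$$\vartheta(P_n)f_n+(1-\vartheta(P_n))u_n.$$
The cutoff contributes $o(1)\rho_n$ to the gradient, because $f_n-u_n\to0$ wherever $\vartheta$ varies. Dirichlet's principle, convexity and the lower bound give
$$a\int\vartheta|\nabla u|^2\le\int\vartheta\,d\nu\le a\int\vartheta|\nabla(u+w)|^2.$$
Taking $w=0$ identifies $\nu$.

Consider the harmonic extension of $\operatorname{Re}P_n$ into $B(0,5)$. Its limit is nonconstant in this disc, by continuity at the boundary. So (11) forces $a>0$. The last display now shows that every limit $u$ is harmonic, which proves (i).

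For (ii), apply (i) to the equilibrium potential, whose energy is bounded by (3). This gives the lower bound. Truncating the approximations (12) of smooth test functions gives the upper bound. The dual statement follows by symmetry, along a further subsequence.

For (iii), the harmonic extension just considered converges to $\operatorname{Re}z$. So (10) with $(r,R)=(1,2)$ and the maximum principle give
$$1\le(2\pi a^*/\log2)\cdot16\pi a.$$
For the other bound, let $\Omega$ be the $1/10$-neighbourhood of $I_j$. Let $u_n$ be the equilibrium potential in $\Omega$ between the discs of radius $1/20$ about the ends of $I_j$. Its limit is continuous and equals $0$ and $1$ on these discs. So its Dirichlet integral is at least an absolute constant $c>0$. By (i), $\operatorname{mod}_n(0,1,I_j)\ge(ca-o(1))\Lambda_n$. Lemma 5 and (ii) give $a^*\le C/a$, with $C$ absolute. ∎

### 7.2 All scales

**Lemma 10.** Some scheme is two-sided.

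*Proof.* If $\lambda$ and $\lambda^*$ are both bounded, apply Proposition 6(i) to each. Otherwise assume, by symmetry, that $\lambda$ is unbounded, and work along its record scales with $\Lambda_n=\lambda(n)$.

Let $E_n$ be the pattern $\{\operatorname{cap}^*_n(0;2,7)>C/\Lambda_n\}$. By Proposition 7 and Lemma 5, for large $C$ and along a subsequence,
$$\lim_{r\to0}\limsup_n\mathbf P\big(E_n^{\theta_{20,r}}\big)=0.$$
The same holds under $\widetilde{\mathbf P}$.

Under $\widetilde{\mathbf P}$, the field $\theta_{20,r}^*\Phi|_{V_0}$ has the law of $\phi+\beta(20,r)/\gamma$. Here $\phi$ is independent of $\beta(20,r)$ and has a fixed law equivalent to $\mathsf m$. Also $\beta(20,r)\to-\infty$. By Fatou's lemma and (4), there are $t_j\le0$ with
$$\liminf_n\mathbf P^{t_j}\big(E_n^{\theta_{20,1}}\big)\to0\quad\text{as }j\to\infty.$$

Choose record scales $n_j$ nearly attaining these lower limits, so large that their zooms by $t_j$ form a scheme. In this new scheme the pattern fails w.h.p. at $\theta_{20,1}$. By Lemma 3, it fails w.h.p. at every allowed $\theta$.

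Thus every fixed square whose enlarged annulus avoids $0$ has dual capacity at most $C/\Lambda_{n_j}$ w.h.p. Applying (7) to all squares of one generation, as in Proposition 6(i), gives U(1/Λ) for the dual. The record property gives $\lambda(e^{t+t_j}n_j)\le\Lambda_{n_j}$ for each $t\le0$ and large $j$. So Proposition 6(i) gives U(Λ). ∎

**Proposition 11.** The standard scheme is two-sided with $\Lambda_n=\lambda(n)$, and $\lambda$ is slowly varying.

*Proof.* Put $k_0=2\pi/\log(5/4)$. Call an integer $n$ *steady* if both of the following hold.

- For all integers $m\in[n/3,3n]$, the ratios $\lambda(m)/\lambda(n)$ and $\lambda^*(m)/\lambda^*(n)$ lie in $[e^{-\delta_0},e^{\delta_0}]$.
- The product $\lambda(n)\lambda^*(n)/k_0^2$ lies in $[1/(2C_2),2C_2]$.

**(A)** *If a scheme with scales $n_j$ is two-sided, then for each $B$ all integers in $[n_j/B,Bn_j]$ are steady for large $j$.*

Take any integers $m_j$ in these intervals. Pass to a subsequence along which $m_j/n_j\to e^t$ and Proposition 9 applies. Its conclusion (ii) persists after zooming by $t$. By Lemma 1 and monotonicity in the radii, it also holds in the standard scheme at the scales $m_j$. Hence
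$$\lambda(m_j)/\Lambda_{n_j}\to ak_0,\qquad\lambda^*(m_j)\Lambda_{n_j}\to a^*k_0.\tag{13}$$
These limits do not depend on $t$. Together with Proposition 9(iii), this proves (A).

**(B)** *Suppose that for each $B$ all integers in $[n_j/B,n_j]$ are steady for large $j$. Then the standard scheme along $n_j$ is two-sided, with $\Lambda_{n_j}=\lambda(n_j)$.*

Fix $s\le0$. By steadiness, for each $t\le s$ and large $j$,
$$\lambda(e^tn_j)\le e^{\delta_0}\lambda(e^sn_j)\,e^{\delta_0(s-t)}.$$
Proposition 6(ii) gives $\lambda(n_j)\le C\lambda(e^sn_j)$, with $C$ independent of $s$. Likewise $\lambda^*(n_j)\le C\lambda^*(e^sn_j)$.

The product $\lambda\lambda^*$ is bounded above and below at steady scales. So these two inequalities imply
$$\lambda(e^sn_j)\le C'\lambda(n_j),\qquad\lambda^*(e^sn_j)\le C'/\lambda(n_j),$$
again with a constant independent of $s$. Proposition 6(i), applied twice, proves (B).

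Let $m_j$ be the scales from Lemma 10. Suppose infinitely many integers are unsteady, and let $n_j+1$ be the first unsteady integer above $m_j$. By (A), $n_j/m_j\to\infty$. By (B), the scheme along $n_j$ is two-sided. By (A) again, $n_j+1$ is steady for large $j$, a contradiction.

So all large integers are steady, and (B) applies to the whole sequence. Slow variation follows from (13). ∎

### 7.3 Proof of (c) and (d)

By Lemma 1, it suffices to treat the standard scheme. Part (d), with $a_n=\lambda(n)/k_0$, follows from Propositions 9 and 11 and (13).

For (c), fix a disc $B$ and a smooth function $f$. The discrete harmonic extension of $f(P_n)$ into $B$ has bounded energy. By Lemma 8 and Proposition 9(i), it converges uniformly in probability to the harmonic extension of $f$. So the exit position of the walk from $B$ converges in law to that of Brownian motion, uniformly in the starting vertex.

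Fix $\epsilon>0$ and a grid of mesh $\epsilon/10$. Run the walk until it exits the disc of radius $\epsilon$ about the nearest grid point, and repeat. A Brownian exit point a.s. has a unique nearest grid point. So, for convergent starting points, any finite number of these successive exit positions converge jointly to their Brownian counterparts.

Brownian motion leaves $B(0,R+1)$ after finitely many such steps. Both paths stay within $3\epsilon$, modulo parametrization, of the polygons through their exit positions. Let $\epsilon\to0$. Brownian motion a.s. crosses $\partial B(0,R)$ immediately on hitting it, so the stopped paths converge as well. Compactness gives uniformity in the starting point. ∎

## 8. Proof of the corollary

**Bipolar orientations.** The sewing of [KMSW] has two kinds of step. A face step $(-i,j)$ is the tile with $L^-=i$ and $R^+=j$, the other counts being zero. An edge step $(1,-1)$ is the quadrilateral with $L^+=R^-=1$. The map $\pi$ collapses this quadrilateral along a diagonal, identifying the removed right corner with the new left corner.

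Each corner is created once and removed once. So each vertex of $M$ consists of one right corner and one left corner. The construction has bounded range and is admissible. Face weights depending only on the degree give correlation $-1/2$.

**Schnyder woods.** These correspond to bipolar orientations in which one side of every face has exactly two edges; see [LSW] and [GHS1, §3]. The triangulation is recovered by joining the middle vertex of that side to the inner vertices of the other side. This again has bounded range. The steps are $(1,-1)$ with probability $1/2$ and $(-i,1)$ with probability $2^{-i-2}$, for $i\ge0$. The correlation is $-1/\sqrt2$.

**The loopless UIPT.** By [BHS], it is encoded by uniform steps in $\{(1,0),(0,1),(-1,-1)\}$, which have correlation $1/2$. The first two steps add triangles. The third glues the active edge to the older of its two neighbouring frontier edges and makes the other one active.

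In our terms, the third step is a quadrilateral with $L^-=R^-=1$, which removes one left and one right corner from the frontier. The map $\pi$ collapses it along a diagonal. This identifies the younger removed corner with the parent, in its tree, of the older one. Call that parent the *successor* of the younger corner.

The *lifetime* of a corner is the interval between its creation and its removal. Each corner has at most one successor. The successor lies on the opposite side, shares a tile with the corner, and has a lifetime containing that of the corner. Vertices of $M$ are the classes generated by this relation, which is read from the order of adjacent tiles. So both (A1) and (A2) follow once chains of successors are shown to have small diameter.

Follow a chain until its position has moved by $1$. All its lifetimes then lie in a bounded rescaled time window. Those shorter than $\epsilon$ lie in a single interval of length $\epsilon$. They contribute at most the corresponding modulus of continuity of $\eta$, plus $o(1)$.

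The number of remaining corners stays bounded as $n\to\infty$. Otherwise, two consecutive nested lifetimes would converge to one interval $[s,t]$ with $s<t$ and $d_L(s,t)=d_R(s,t)=0$. Almost surely there is no such interval. Indeed, after a linear change of coordinates it would give a Brownian excursion from apex to apex in a cone of angle $2\pi/3$. On a time grid of mesh $\delta$, the heat kernel of this cone gives probability $\delta^{5/2-o(1)}$ for each of the $O(\delta^{-2})$ pairs of approximate endpoints.

Each of the boundedly many remaining links moves the position by $o(1)$, by Lemma 2(a). Letting $\epsilon\to0$ proves admissibility.

**The simple core.** Collapse each maximal region enclosed by a 2-cycle to an edge. Every point is enclosed by only finitely many 2-cycles, and the result, suitably rooted, is the simple UIPT [AS].

The finitely many 2-cycles around tile $0$ become microscopic as $n\to\infty$. Any other 2-cycle enclosing a cell located in a fixed disc must meet a slightly larger disc, by Lemma 2(b). It is then microscopic by (A1), and so is the region it encloses, by Lemma 2(c). Hence the collapse preserves (A1). It also preserves (A2), with the rule that collapses the enclosed regions visible in the patch. ∎
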